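\documentclass[12pt,a4paper]{article}

\usepackage[english]{babel}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{bbm,cite}

\numberwithin{equation}{section}

\newcommand{\Id}{\mathbbm{1}}
\newcommand{\Or}{\mathcal{O}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dx}{\mathrm{d}}
\newcommand{\I}{{\rm i}}
\newcommand{\e}{\varepsilon}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Cr}{\mathcal{C}}
\newcommand{\Lg}{\mathcal{L}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\Re}{\mathrm{Re}}

\newtheorem{prop}{Proposition}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{defin}[prop]{Definition}

\title{The generator of the KPZ fixed point\\ and TASEP fluctuations}
\author{Claude}
\date{Autonomous unpublished manuscript}

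\begin{document}
\maketitle \sloppy

\begin{abstract}
The Airy$_1$, Airy$_2$ and Airy$_{2\to1}$ processes are marginals of one Markov process, the KPZ fixed point, which has so far been constructed only from exact solutions. We find an equation that determines it. Lower a Brownian curve until it touches the interface. The equation says that, on average, this curve moves by $\partial_tW=\frac14{:}(\partial_xW)^2{:}$, with neither noise nor viscosity. This defines an explicit generator. We prove that its martingale problem is well posed for every upper semicontinuous initial profile of at most linear growth, and that the solution is the KPZ fixed point. As consequences we obtain the scaling limit of the TASEP without determinantal formulas, a convergence criterion for other models, and a Stein-type characterization of the Airy$_2$ process.
\end{abstract}

\section{Introduction}
The large time fluctuations of one-dimensional growth models in the Kardar-Parisi-Zhang (KPZ) class~\cite{KPZ86} are expected to depend on the initial profile, but not on the model. The limit processes were found one at a time, by solving special models. Curved profiles lead to the Airy$_2$ process~\cite{PS02} and flat ones to the Airy$_1$ process~\cite{Sas05}. Borodin, Ferrari and Sasamoto~\cite{BFS08} found the Airy$_{2\to1}$ process, which joins the two, in the totally asymmetric simple exclusion process (TASEP). Matetski, Quastel and Remenik~\cite{MQR21} then solved the TASEP for all initial conditions. They obtained a Markov process, the \emph{KPZ fixed point}, of which the three Airy processes are marginals. It has a variational description through the directed landscape~\cite{DOV22}.

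These constructions give the transition probabilities, but no equation of motion. Under the $1{:}2{:}3$ scaling the viscosity and the noise of the KPZ equation both disappear, which formally leaves $\partial_th=\frac14(\partial_xh)^2$. The limit is random, so it is not the viscosity solution of this equation; see the discussions in~\cite{CQR15,MQR21}. Its driving noise is black rather than white~\cite{HP24}. To our knowledge, no generator or martingale problem for the KPZ fixed point has been known. Thus the class has lacked the tool by which one usually identifies the limit of a model that cannot be solved.

In this paper we supply this tool. In the theory of viscosity solutions~\cite{CL83} one touches $h$ from above by a smooth curve and imposes the equation on that curve. We use a \emph{Brownian} curve instead. If $B$ is a Brownian motion, then $W=B+\max(h-B)$ is its lowest translate above $h$. We require that
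\begin{equation}\label{eqIntro}
\partial_tW=\tfrac14{:}(\partial_xW)^2{:}
\end{equation}
holds weakly after averaging over $B$, where the colons denote the Wick square. We obtain the following results.\\[0.5em]
\textbf{(1) Well-posedness.} The resulting martingale problem has exactly one solution for each initial profile. A solution is not assumed to be Markov, stationary, monotone, continuous or locally Brownian.\\[0.5em]
\textbf{(2) A construction without formulas.} The rescaled TASEP converges to this solution, which is therefore the KPZ fixed point. The proof of convergence uses no Fredholm determinant, RSK correspondence or line ensemble.\\[0.5em]
\textbf{(3) A convergence criterion.} Every tight family of approximate solutions converges to the KPZ fixed point.\\[0.5em]
\textbf{(4) A characterization of the Airy$_2$ process.} Its law is the only one that satisfies the self-similar form of (\ref{eqIntro}).\\[0.5em]
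We do not verify the criterion for a non-integrable model here.

Uniqueness is proved by duality. We pair an arbitrary solution with a KPZ equation of small viscosity that runs backwards in time. A Gaussian computation shows that the two generators cancel, up to the viscosity times one overlap. This is the overlap between a near-minimum and a near-maximum of the same Brownian path, and the Harris inequality bounds it uniformly in the profile.

The closest earlier characterizations are of a different kind. Dauvergne and Zhang~\cite{DZ24} characterize the directed landscape among couplings of the KPZ fixed point, taking the latter as given. Aggarwal and Huang~\cite{AH23} characterize the Airy line ensemble by its Gibbs property. For the KPZ \emph{equation}, a well-posed martingale problem is provided by energy solutions~\cite{GJ14,GP18,GP20}. Convergence of further solvable models is proved in~\cite{Vir20,Wu23,ACH24}.

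We borrow several ideas. Vir\'ag~\cite{Vir20} tests growth models against Brownian motions with drift. Quastel and Sarkar~\cite{QS23} compare generators using skew time reversibility. Gaussian integration by parts was applied to KPZ models by Pimentel~\cite{Pim22} and by Gu and Quastel~\cite{GQ24}. Uniqueness by duality with a stochastic heat equation goes back to Mytnik~\cite{Myt98}, and the constant $\theta^3/12$ below comes from an identity of Rains~\cite{Rai00}.

\emph{Outline.} Section~\ref{SectModel} contains the definitions and results. In Section~\ref{SectGen} we compute with smoothed maxima, and in Section~\ref{SectDual} we prove uniqueness. Section~\ref{SectTASEP} treats the TASEP, existence and the corollaries. The explicit form of the generator is derived in Appendix~\ref{AppExplicit}, and a bound on near-ties is proved in Appendix~\ref{AppTies}.

\section{Model and results}\label{SectModel}
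We describe the TASEP by its height function $\mathsf h(t,\cdot)$. This is a path on $\Z$ with steps $\pm1$, the up-steps being the particles. Each local maximum moves down by $2$ at rate one. For $\delta>0$ we set
\begin{equation}
h^\delta_t(x)=\delta\,\mathsf h(2\delta^{-3}t,2\delta^{-2}x)+\delta^{-2}t ,
\end{equation}
with linear interpolation in $x$.

For $K>0$ and $c\in\R$, let $\U_{K,c}$ be the set of upper semicontinuous $h:\R\to[-\infty,\infty)$ such that
\begin{equation}
h(x)\leq K+c|x|\ \text{ for all }x,\qquad \max_{[-K,K]}h\geq-K .
\end{equation}
This set is compact for the local Hausdorff convergence of hypographs. Our state space is
\[
\U_\theta=\bigcup_{K>0,\ c<\theta}\U_{K,c},
\]
with its Borel $\sigma$-algebra. The union of the $\U_\theta$ is the state space of~\cite{MQR21}. A family of laws on $\U_\theta$ is called \emph{tight} if, for each $\e>0$, one of the sets $\U_{K,c}$ with $c<\theta$ has mass at least $1-\e$ under all of them. We write $\la f,g\ra=\int_\R fg\,\dx x$.

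\begin{defin}[The generator]\label{Defin}
Fix $\theta\geq0$. Let $B$ be a two-sided Brownian motion with $B(0)=0$ and $\E B(x)^2=2|x|$, and put $w(x)=B(x)+\theta|x|$. For $h\in\U_\theta$ set
\begin{equation}
M^h=\max_x\,(h(x)-w(x)),\qquad W=w+M^h .
\end{equation}
Call a complex $\kappa\in C_c^\infty(\R)$ \emph{admissible} if $\Re\int\kappa=-\theta$. For such $\kappa$ define
\begin{align}
V_\kappa(h)&=\E\big[e^{\theta M^h+\la\kappa,W\ra}\big],\\
\Lg V_\kappa(h)&=\lim_{\ell\to0}\E\Big[e^{\theta M^h+\la\kappa,W\ra}\Big(\frac14\int\kappa(y)\Big[\Big(\frac{W(y+\ell)-W(y)}{\ell}\Big)^2-\frac2\ell\Big]\dx y+\frac{\theta^3}{12}\Big)\Big].\label{eqGen}
\end{align}
\end{defin}

\noindent\textbf{Remarks:} For $\theta=0$, formula (\ref{eqGen}) is the weak form of (\ref{eqIntro}). A positive $\theta$ is needed only to let $W$ lie above profiles that do not decay. The weight $e^{\theta M^h}$ then compensates for the kink of $w$ at the origin, see (\ref{eqShift}).

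The maximum defining $M^h$ is attained at a single point $X$, almost surely. Indeed, the maxima to the left and to the right of a given interval differ by the increment of $w$ across it plus an independent variable. Put
\begin{equation}
\zeta=\theta+\int\kappa\ \in\I\R,\qquad k(y)=\frac12\int\kappa(x)\sgn(x-y)\,\dx x .
\end{equation}
Then $V_\kappa(h)=\E e^{\zeta M^h+\la\kappa,w\ra}$. In Appendix~\ref{AppExplicit} we show that the limit (\ref{eqGen}) exists and equals
\begin{equation}\label{eqExplicit}
\Lg V_\kappa(h)=\E\Big[e^{\zeta M^h+\la\kappa,w\ra}\Big(\frac{\theta^3}{12}+\frac14\int\kappa(y)\big(\zeta\sgn(y-X)+2k(y)\big)\dx w(y)\Big)\Big].
\end{equation}
The last integral is defined pathwise, by parts. Hence $V_\kappa$ and $\Lg V_\kappa$ are bounded on $\U_\theta$ and continuous on each $\U_{K,c}$, $c<\theta$.

A measurable family $(\mu_t)_{t\geq0}$ of laws on $\U_\theta$ solves the \emph{forward equation} if, for all $t$ and all admissible $\kappa$,
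\begin{equation}\label{eqForward}
\int V_\kappa\,\dx\mu_t-\int V_\kappa\,\dx\mu_0-\int_0^t\dx s\int\Lg V_\kappa\,\dx\mu_s=0 .
\end{equation}
A process $(h_t)$ in $\U_\theta$ solves the \emph{martingale problem} if
\[
\E\big[\Psi\,(V_\kappa(h_t)-V_\kappa(h_s))\big]=\int_s^t\E\big[\Psi\,\Lg V_\kappa(h_r)\big]\dx r
\]
for all $s<t$, all admissible $\kappa$ and all bounded functions $\Psi$ of $(h_r)_{r\leq s}$. For a progressively measurable process this says that $V_\kappa(h_t)-\int_0^t\Lg V_\kappa(h_r)\dx r$ is a martingale.

Our main result is the following.
\begin{thm}\label{ThmMain}
Fix $\theta\geq0$.
\begin{itemize}
\item[(a)] For every initial law on $\U_\theta$, the forward equation has exactly one solution.
\item[(b)] For every initial law on $\U_\theta$, the martingale problem has a solution. It is unique in the sense of finite-dimensional distributions, and it is Markov.
\item[(c)] Let $c<\theta$ and let $h_0^\delta\to h_0$ in $\U_{K,c}$. Then the rescaled TASEP $h^\delta$ converges, in the sense of finite-dimensional distributions, to the solution started from $h_0$.
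\end{itemize}
\end{thm}

In~\cite{MQR21} the KPZ fixed point is obtained as the limit of $h^\delta$. By (c), \emph{the unique solution of the martingale problem is the KPZ fixed point}. That reference is used only to give names to the limit and its marginals. In particular:
\begin{itemize}
\item if $h_0$ is the narrow wedge, equal to $0$ at the origin and $-\infty$ elsewhere, then $h_1(x)+x^2$ is the Airy$_2$ process;
\item if $h_0=0$, then $2^{-1/3}h_1(2^{2/3}x)$ is the Airy$_1$ process;
\item if $h_0=0$ on $x\leq0$ and $h_0=-\infty$ on $x>0$, which is the case of~\cite{BFS08}, then $h_1(-x)+\min\{0,x\}^2$ is the Airy$_{2\to1}$ process.
\end{itemize}
In the last two cases any $\theta>0$ can be used. We also have the following two consequences.

\begin{cor}[Convergence criterion]\label{CorCrit}
Let $(\mu^n_t)_{t\geq0}$, $n\geq1$, be measurable families of laws on $\U_\theta$. Assume that $(\mu_t^n)_n$ is tight for each $t$, that $\mu^n_0$ converges, and that the left side of (\ref{eqForward}) tends to $0$ for each $t$ and each admissible $\kappa$. Then $\mu^n_t$ converges for every $t$, and the limit solves the forward equation.
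\end{cor}

\begin{cor}[Characterization of the Airy$_2$ process]\label{CorStein}
Let $\theta=0$ and let $\mathfrak h$ be a random element of $\U_0$, independent of $B$, with $\E(M^{\mathfrak h})^2<\infty$. Then $\mathfrak h(x)+x^2$ is the Airy$_2$ process if and only if, for all admissible $\kappa$,
\begin{equation}\label{eqStein}
\E\,\Lg V_\kappa(\mathfrak h)=\E\big[e^{\la\kappa,W\ra}\la\kappa+\tfrac23y\kappa',W\ra\big].
\end{equation}
\end{cor}
Equation (\ref{eqStein}) is the weak form of $\frac14{:}W'^2{:}=\frac13W-\frac23yW'$.

\section{Generator and its approximations}\label{SectGen}

\subsubsection*{Integration by parts}
We say that a functional $G$ of the path has \emph{degree} $d$ if $G(w+c)=e^{dc}G(w)$ for constants $c$. For $y>0$, the weight $e^{-\theta w(y)}$ has mean one and changes the drift of $w$ on $[0,y]$ from $\theta$ to $-\theta$. The case $y<0$ is symmetric. Hence, for $G$ of degree $-\theta$,
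\begin{equation}\label{eqShift}
\E\,G(w)=\E\,G(w(\cdot-y)),\qquad y\in\R .
\end{equation}

Let $D_y$ be the derivative in the direction $\frac12\sgn(\cdot-y)$. For $G$ of degree $-\theta$ and deterministic bounded $f$ with compact support,
\begin{equation}\label{eqIBP}
\E\Big[G\int f\,\dx w\Big]=2\,\E\int f(y)D_yG\,\dx y .
\end{equation}
To see this, let $u=\frac12\int f(y)\sgn(\cdot-y)\dx y$, so that $u'=f$. The derivative of $G$ in the direction $u-u(0)$ is $\int fD_yG\,\dx y+\theta u(0)G$. Gaussian integration by parts gives (\ref{eqIBP}) with $\dx B$ on the left and an extra $2\theta u(0)\E G$ on the right. This term cancels the drift of $w$, because $2u(0)=-\int f\sgn$.

\subsubsection*{Soft maxima}
Let $\Cr$ be the set of continuous $\rho\geq0$, $\rho\not\equiv0$, that decay faster than any exponential. For $Z,\rho\in\Cr$ and $\alpha,\beta>0$ define the \emph{soft maxima} and their Gibbs densities
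\begin{equation}
\begin{aligned}
M&=\alpha^{-1}\ln\la Z,e^{-\alpha w}\ra, & p&=Ze^{-\alpha(w+M)},\\
N=N_\rho&=\beta^{-1}\ln\la\rho,e^{\beta w}\ra, & q&=\rho\, e^{\beta(w-N)} .
\end{aligned}
\end{equation}
Put $a(y)=D_yM$ and $b(y)=D_yN$. Both lie in $[-\frac12,\frac12]$, and
\begin{equation}
a'=p,\qquad b'=-q,\qquad D_y^2M=\alpha(\tfrac14-a^2),\qquad D_y^2N=\beta(\tfrac14-b^2).
\end{equation}

Each $h\in\U_\theta$ is approximated by soft maxima. Fix a smooth $\chi\geq0$ with compact support and $\sum_{k\in\Z}\chi(\cdot-k)=1$. Choose points $(x_i,h(x_i))$ dense in the finite part of the graph of $h$, and take $Z=\sum_{i\leq\alpha}e^{\alpha h(x_i)}\alpha\chi(\alpha(\cdot-x_i))$. Denote the corresponding objects by $M_\alpha$ and $p_\alpha$. Almost surely,
\begin{equation}\label{eqHard}
M_\alpha\to M^h,\qquad p_\alpha(x)\dx x\to\delta_X\qquad\text{as }\alpha\to\infty .
\end{equation}

We also approximate $N_\rho$ by functions of finitely many averages of $w$. With $\kappa_k=n\chi(n\,\cdot-k)$, set
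\begin{equation}
N_n=\frac1\beta\ln\Big(\frac1n\sum_{|k|\leq n^2}\rho(k/n)\,e^{\beta\la\kappa_k,w\ra}\Big).
\end{equation}
For $N=N_n$ we let $q(y)=\delta N/\delta w(y)$ and $b=D_yN$, so that again $b'=-q$.

Fix a function $F:\R\to\mathbb C$ which is bounded together with all its derivatives, and put
\begin{equation}
H(M,N)=e^{-\theta N}F(M+N).
\end{equation}
This functional and its partial derivatives $H_N,H_{MN},\ldots$ have degree $-\theta$ and are $\Or(e^{-\theta N})$. Define
\begin{equation}\label{eqGamma}
\Gamma(M,N)=\E\Big[H_{MN}\int\big(q\,D_y^2M+p\,D_y^2N\big)\dx y+\int q\,(a\partial_M+b\partial_N)^2H_N\,\dx y\Big].
\end{equation}
The chain rule gives $D_yH_N=aH_{MN}+bH_{NN}$ and
\[
D_y^2H_N=(a\partial_M+b\partial_N)^2H_N+H_{MN}D_y^2M+H_{NN}D_y^2N .
\]
Since $D_y^2N$ vanishes as $y\to\pm\infty$, an integration by parts in $y$ shows that
\begin{equation}\label{eqGamma2}
\Gamma(M,N)=\E\int\Big(q\,D_y^2H_N-D_yH_N\,\frac{\dx}{\dx y}D_y^2N\Big)\dx y .
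\end{equation}
The next two propositions show that $\Gamma$ arises both from the generator $\Lg$ and from the KPZ equation.

\begin{prop}[Inviscid dynamics]\label{PropCyl}
For $N=N_n$ and every soft maximum $M$,
\begin{equation}\label{eqCyl}
\Gamma(M,N)=\frac12\,\E\int D_y\big(H_N\,q(y)\big)\,\dx w(y),
\end{equation}
where $D_y$ acts on $q(y)$ with the argument $y$ frozen.
\end{prop}
\begin{proof}
Write $a(y)=\frac12\int\sgn(y-x)p(x)\dx x$. The integrand in (\ref{eqCyl}) is then a mixture of terms $Gf(y)$, with $G$ of degree $-\theta$ and $f$ deterministic. By (\ref{eqIBP}) the right side equals
\[
\E\int\big(q\,D_y^2H_N+2D_yH_N\,D_yq(y)+H_N\,D_y^2q(y)\big)\dx y .
\]
The $y$-derivative of the direction $\frac12\sgn(\cdot-y)$ is $-\delta_y$. Therefore $2D_yq(y)=-\frac{\dx}{\dx y}D_y^2N$ and $3D_y^2q(y)=-\frac{\dx}{\dx y}D_y^3N$. The last term integrates to zero, because $D_y^3N=0$ for large $|y|$. What remains is (\ref{eqGamma2}).
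\end{proof}

Let $\rho_t$ solve the It\^o stochastic heat equation
\begin{equation}\label{eqSHE}
\partial_t\rho=\frac1{4\beta}\partial_x^2\rho+\frac{\beta^3}{12}\rho+\sqrt\beta\,\rho\,\xi,\qquad\rho_0\in\Cr,
\end{equation}
where $\xi$ is a space-time white noise independent of $w$. Thus $\beta^{-1}\ln\rho$ solves the KPZ equation with viscosity $1/(4\beta)$. We use the following standard facts. The solution stays in $\Cr$, and for every $\lambda>0$ the variable
\begin{equation}\label{eqNorm}
\nn(\rho)=1+\sup_xe^{2\lambda|x|}\rho(x)+\la\rho,e^{-\lambda|\cdot|}\ra^{-1},
\end{equation}
evaluated at $\rho_t$, has all moments bounded on finite time intervals. The bound on the supremum follows from the usual moment estimates and Kolmogorov's criterion~\cite{Shi94}. The bound on the last term follows from Jensen's inequality, since the Green's function of (\ref{eqSHE}) divided by the heat kernel has bounded negative moments~\cite{MF14,AJRS22}.

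\begin{prop}[Viscous dynamics]\label{PropSHE}
For every soft maximum $M$,
\begin{equation}\label{eqViscous}
\frac{\dx}{\dx t}\E H(M,N_{\rho_t})=\E\,\Gamma(M,N_{\rho_t})+\frac1{2\beta}\E\big[H_{MN}\la p,q\ra\big].
\end{equation}
In particular,
\begin{equation}\label{eqRains}
\E\,e^{-\theta N_{\rho_t}}=e^{-\theta^3t/12}\,\E\,e^{-\theta N_{\rho_0}} .
\end{equation}
\end{prop}
\begin{proof}
Put $Y=e^{\beta w}$. Suppose first that $\rho$ is smooth, with rapidly decaying derivatives. The It\^o drift of $H(M,N_\rho)$ under (\ref{eqSHE}) is
\begin{equation}\label{eqDrift}
\mathcal SH=H_N\Big(\frac{\la\rho'',Y\ra}{4\beta^2\la\rho,Y\ra}+\frac{\beta^2}{12}-\frac12\la q,q\ra\Big)+\frac1{2\beta}H_{NN}\la q,q\ra .
\end{equation}
We claim that its average over $w$ is $\Gamma(M,N)+\frac1{2\beta}\E[H_{MN}\la p,q\ra]$.

Let $G$ have degree $-\beta-\theta$. By (\ref{eqShift}) we may compute $\E[GY(y+\e)]$ with $w$ centered at $y$. The Cameron-Martin formula then gives
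\[
\E[GY(y+\e)]=e^{(\beta^2+\beta\theta)\e}\,\E\big[G\big(w+2\beta\min\{(\cdot-y)_+,\e\}\big)\big].
\]
The derivative of $G$ in the direction $\Id_{(y,\infty)}$ is $D_yG-\frac12(\beta+\theta)G$. Hence
\begin{equation}\label{eqRule}
\frac{\dx}{\dx y}\E[GY(y)]=2\beta\,\E[Y(y)D_yG].
\end{equation}
Apply this twice to $G=e^{-\beta N}H_N$, using $\frac{\dx}{\dx y}D_yG=-\delta G/\delta w(y)$. After moving the two derivatives off $\rho$, we obtain
\begin{equation}\label{eqTwice}
\E\Big[H_N\frac{\la\rho'',Y\ra}{4\beta^2\la\rho,Y\ra}\Big]=\E\int q\,e^{\beta N}\Big(D_y^2G-\frac1{2\beta}\frac{\delta G}{\delta w(y)}\Big)\dx y .
\end{equation}
Here
\begin{align*}
e^{\beta N}D_y^2G&=D_y^2H_N-2\beta b\,D_yH_N+\beta^2(2b^2-\tfrac14)H_N,\\
e^{\beta N}\frac{\delta G}{\delta w(y)}&=qH_{NN}-pH_{MN}-\beta qH_N .
\end{align*}
We have $2\beta bq=\frac{\dx}{\dx y}D_y^2N$. So the first two terms of the first line contribute $\Gamma(M,N)$, by (\ref{eqGamma2}). Since $\int qb^2\dx y=\frac1{12}$, the third term contributes $-\frac{\beta^2}{12}\E H_N$, which cancels the constant in (\ref{eqDrift}). The second line cancels both $\la q,q\ra$ terms of (\ref{eqDrift}) and leaves $\frac1{2\beta}\E[H_{MN}\la p,q\ra]$. This proves the claim.

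Now apply It\^o's formula to $H(M,N_{j_\e*\rho_t})$, where $j_\e$ is a smooth even mollifier with compact support. The drift is (\ref{eqDrift}) for $j_\e*\rho_t$, except that $\la q,q\ra$ is replaced by $\la\tilde q,\tilde q\ra$, with $\tilde q=\rho_t\,(j_\e*Y)/\la\rho_t,j_\e*Y\ra$. As $\e\to0$, these two quantities converge almost surely to the same limit, and the terms of the claim converge to those for $\rho_t$. All of them are bounded in $L^2$, by the moment bounds for (\ref{eqNorm}) and the exponential moments of $w$. This gives (\ref{eqViscous}).

For $F=1$ we have $H_M=0$ and $\Gamma=-\theta^3\,\E[H\int qb^2\dx y]=-\frac{\theta^3}{12}\E H$. This gives (\ref{eqRains}).
\end{proof}

The factor $D_y^2M$ in (\ref{eqGamma}) becomes singular as $\alpha\to\infty$. The following estimates are nevertheless uniform in $M$.

\begin{prop}[Uniform approximation]\label{PropApprox}
Let $\beta\geq\max\{1,\theta\}$. There are $\lambda$ and $C$ such that, for every $\rho\in\Cr$,
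\begin{equation}
\sup_M|\Gamma(M,N_\rho)|\leq C\nn(\rho)^3,\qquad\lim_{n\to\infty}\sup_M|\Gamma(M,N_n)-\Gamma(M,N_\rho)|=0 .
\end{equation}
The suprema run over all soft maxima, that is, over all $\alpha$ and $Z$.
\end{prop}
\begin{proof}
Set
\begin{equation}\label{eqTheta}
\|w\|_j=\sup_{|x|,|x'|\leq j}\frac{|w(x)-w(x')|}{\min\{1,|x-x'|\}^{1/4}},\qquad\Theta=\sum_{j\geq1}e^{2\beta\|w\|_j-\lambda(j-1)} .
\end{equation}
The seminorm $\|w\|_j$ is at most the sum of $2j$ independent H\"older seminorms on unit intervals. So we can fix $\lambda$ with $\E\Theta^{10}<\infty$. Proposition~\ref{PropTies} in Appendix~\ref{AppTies} then gives
\begin{equation}\label{eqTiesUsed}
\sup_M\E\Big[\Theta^5\int e^{-\lambda|y|}D_y^2M\,\dx y\Big]<\infty .
\end{equation}

We have $e^{\beta|w(y)|}\leq\Theta e^{\lambda|y|}$. Writing $\nn=\nn(\rho)$, it follows that
\[
e^{-\beta N}\leq\nn\Theta,\qquad e^{-\theta N}\leq\nn\Theta,\qquad q(y)\leq\nn^2\Theta^2e^{-\lambda|y|}.
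\]
The first term of (\ref{eqGamma}) is therefore at most $C\nn^3$, by (\ref{eqTiesUsed}). The other two are at most $C\nn$, because $a$, $b$ and $D_y^2N$ are bounded and $p,q$ are probability densities.

Now fix $\rho$. Let $q_n,b_n$ belong to $N_n$, and let $\e_n$ denote deterministic sequences tending to $0$. We have
\[
e^{\beta N_n}q_n(y)=\sum_{|k|\leq n^2}\rho(k/n)\chi(ny-k)e^{\beta\la\kappa_k,w\ra}.
\]
This differs from $\rho(y)e^{\beta w(y)}$ by at most $\e_n\Theta e^{-\lambda|y|}$, by the H\"older bound on $w$ and the uniform continuity of $e^{2\lambda|y|}\rho(y)$. Also $e^{-\beta N_n}\leq C\Theta$. Hence
\[
|N_n-N|\leq\e_n\Theta^2,\qquad|q_n-q|\leq\e_n\Theta^4e^{-\lambda|y|},\qquad|b_n-b|\leq\e_n\Theta^4 .
\]
Next, $D_y^2N_n$ is $\beta$ times the variance of $\la\kappa_k,\frac12\sgn(\cdot-y)\ra$ under the Gibbs weights on $k$. This quantity equals $\pm\frac12$ for all but a bounded number of $k$, and each weight is at most $C\Theta^2/n$. Thus $|D_y^2N_n-D_y^2N|\leq\e_n\Theta^4$. Insert these bounds in (\ref{eqGamma}). The difference of the two values of $\Gamma$ is at most
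\[
\e_n\,\E\Big[\Theta^5\Big(1+\int e^{-\lambda|y|}D_y^2M\,\dx y\Big)\Big],
\]
and (\ref{eqTiesUsed}) finishes the proof.
\end{proof}

\section{Duality analysis}\label{SectDual}
Let $g$ be a continuous function on a compact interval $J$, and put $N^g=\max_J(g+w)$. Let $\chi_J$ be a continuous function that is positive in the interior of $J$ and zero elsewhere. Let $U$ be uniform on $[0,r]$, with $0<r\leq1$, and independent of everything else. From now on we start (\ref{eqSHE}) from
\begin{equation}\label{eqDualStart}
\rho_0=(\chi_Je^{\beta g})(\cdot-U).
\end{equation}

\begin{proof}[Proof of uniqueness in Theorem~\ref{ThmMain}]
Let $\mu$ and $\mu'$ solve the forward equation, with $\mu_0=\mu_0'$. By Proposition~\ref{PropDuality} below, the integrals of $\E H(M^h,N_{\rho_0})$ against $\mu_t$ and $\mu_t'$ differ by $\Or(1/\beta)$. Let $\beta\to\infty$ and then $r\to0$. By dominated convergence, the integrals of $\E H(M^h,N^g)$ agree. This holds for all $F$ and $g$, so $\mu_t=\mu'_t$ by Proposition~\ref{PropInjective}.

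Now let $(h_t)$ solve the martingale problem. Reweight its law by a bounded $\Psi\geq0$ of mean one that depends on the past up to time $s$. The laws of $h_{s+t}$, $t\geq0$, then solve the forward equation, so they are determined by the reweighted law of $h_s$. By induction on the number of times, the initial law determines all finite-dimensional distributions.
\end{proof}

\begin{prop}[Extension of the forward equation]\label{PropExtend}
Let $\beta\geq\max\{1,\theta\}$ and $\rho\in\Cr$. For $h\in\U_\theta$ the limit $\Gamma(h,\rho)=\lim_{\alpha\to\infty}\Gamma(M_\alpha,N_\rho)$ exists, and $|\Gamma(h,\rho)|\leq C\nn(\rho)^3$. Every solution of the forward equation satisfies, in integrated form,
\begin{equation}\label{eqExtend}
\frac{\dx}{\dx t}\int\E H(M^h,N_\rho)\,\mu_t(\dx h)=\int\Big(\Gamma(h,\rho)+\frac{\theta^3}{12}\E H(M^h,N_\rho)\Big)\mu_t(\dx h).
\end{equation}
\end{prop}
\begin{proof}
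Fix $n$ large and an index $k_0$ with $\rho(k_0/n)>0$. Consider functions
\[
\phi(W)=e^{-\theta\la\kappa_{k_0},W\ra}f\big((\la\kappa_k,W\ra)_{|k|\leq n^2}\big),\qquad V_\phi(h)=\E[e^{\theta M^h}\phi(W)],
\]
and write $\phi_y=\delta\phi/\delta W(y)$. If $f$ is an imaginary exponential, then $V_\phi$ is one of the $V_\kappa$, and (\ref{eqExplicit}) reads
\begin{equation}\label{eqCylGen}
\Lg V_\phi(h)=\frac{\theta^3}{12}V_\phi(h)+\frac12\,\E\int D_y\big(e^{\theta M^h}\phi_y(w+M^h)\big)\dx w(y),
\end{equation}
where $D_yM^h=\frac12\sgn(y-X)$. This expression is linear in $f$ and its first two derivatives. The coefficients are bounded by an integrable variable that does not depend on $h$. So (\ref{eqForward}) extends to $f\in C_c^\infty$ by Fourier inversion. By bounded convergence it then extends to all $f$ that are bounded together with their derivatives.

The function $\phi=e^{-\theta N_n}F(N_n)$ is of this form, because $N_n-\la\kappa_{k_0},\cdot\ra$ is bounded below. For this $\phi$ we have
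\[
e^{\theta M^h}\phi(W)=H(M^h,N_n),\qquad e^{\theta M^h}\phi_y(W)=H_Nq(y).
\]
By Proposition~\ref{PropCyl} and (\ref{eqHard}), the last term of (\ref{eqCylGen}) equals $\lim_\alpha\Gamma(M_\alpha,N_n)$. By Proposition~\ref{PropApprox}, $\Gamma(h,\rho)$ exists and is the limit of this term as $n\to\infty$, uniformly in $h$. Letting $n\to\infty$ in the forward equation gives (\ref{eqExtend}).
\end{proof}

\begin{prop}[Duality estimate]\label{PropDuality}
Let $\rho_t$ start from (\ref{eqDualStart}), with $\beta\geq\max\{1,\theta\}$. Every solution of the forward equation satisfies
\begin{equation}
\Big|\int\E H(M^h,N_{\rho_0})\,\mu_T(\dx h)-e^{\theta^3T/12}\int\E H(M^h,N_{\rho_T})\,\mu_0(\dx h)\Big|\leq\frac C\beta .
\end{equation}
The constant $C$ depends neither on $\beta$ nor on the solution.
\end{prop}
\begin{proof}
The main step is the following bound for $N=N_{\rho_t}$, with $C$ independent of $\beta$, $t$ and the soft maximum $M$:
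\begin{equation}\label{eqOverlap}
\E\big[e^{-\theta N}\la p,q\ra\big]\leq C .
\end{equation}
Condition on $\rho=\rho_t$ and fix $x$. The functional $e^{-\theta N}p(x)q(x)$ has degree $-\theta$. By (\ref{eqShift}) we may center $w$ at $x$, so that $w(x)=0$. Then
\[
p(x)=\frac{Z(x)}{\la Z,e^{-\alpha w}\ra},\qquad e^{-\theta N}q(x)=\frac{\rho(x)}{\la\rho,e^{\beta w}\ra^{1+\theta/\beta}} .
\]
The first is an increasing function of $w$ and the second is a decreasing one. The values of $w$ are increasing functions of its independent increments, read outwards from $x$. The Harris inequality therefore applies. Undoing the centering and averaging over $\rho$, we get
\begin{equation}\label{eqHarris}
\E\big[e^{-\theta N}p(x)q(x)\big]\leq\E\big[e^{-\theta w(x)}p(x)\big]\,f(x),\qquad f(x)=\E\big[e^{-\theta N}q(x)\big].
\end{equation}

Since $p$ is a probability density, (\ref{eqShift}) gives
\[
\int_j^{j+1}\E\big[e^{-\theta w(x)}p(x)\big]\dx x\leq\E\max_{[0,1]}e^{-\theta w}\qquad\text{for all }j .
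\]
Let $f_0$ be the function $f$ for $U=0$. By (\ref{eqShift}) and the translation invariance of the noise, $f(x)=r^{-1}\int_0^rf_0(x-u)\dx u$. Using (\ref{eqRains}),
\[
\sum_{j\in\Z}\sup_{[j,j+1]}f\leq\frac2r\int f_0\,\dx x=\frac2r\,\E e^{-\theta N_{\rho_t}}\leq\frac2r\,\E e^{-\theta N_{\rho_0}} .
\]
The right side is bounded in $\beta\geq1$, because $N_{\rho_0}\geq\min_{J+[0,1]}w-C$. Integrating (\ref{eqHarris}) over $x$ proves (\ref{eqOverlap}).

Now set
\[
A(s,t)=e^{-\theta^3s/12}\int\E H(M^h,N_{\rho_t})\,\mu_s(\dx h).
\]
By Proposition~\ref{PropExtend},
\[
\partial_sA=e^{-\theta^3s/12}\int\E\,\Gamma(h,\rho_t)\,\mu_s(\dx h).
\]
Take $M=M_\alpha$ in the integrated form of (\ref{eqViscous}) and let $\alpha\to\infty$. Dominated convergence applies, by Proposition~\ref{PropApprox} and the bound on $q$ in its proof. We obtain
\[
\partial_tA=\partial_sA+\frac{e^{-\theta^3s/12}}{2\beta}\int\E\big[H_{MN}\,q(X)\big]\mu_s(\dx h).
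\]
By (\ref{eqOverlap}) the last term is at most $C/\beta$ in absolute value. Both partial derivatives are locally bounded. By Fubini's theorem (see~\cite[Lemma~4.4.10]{EK86}), for almost every $T$,
\[
A(T,0)-A(0,T)=\int_0^T(\partial_sA-\partial_tA)(s,T-s)\,\dx s .
\]
The left side is continuous in $T$, so the estimate holds for every $T$.
\end{proof}

\begin{prop}[The touching curve determines the profile]\label{PropInjective}
A law $\mu$ on $\U_\theta$ is determined by the numbers $\int V_\kappa\,\dx\mu$. It is also determined by the numbers $\int\E H(M^h,N^g)\mu(\dx h)$.
\end{prop}
\begin{proof}
Let $h$ have law $\mu$, and let $\nu$ be the law of $W$ weighted by $e^{\theta W(0)}$. Note that $W(0)=M^h$. Fix a real admissible $\kappa_0$. The first family contains the characteristic functional of the finite measure $e^{\la\kappa_0,W\ra}\nu$, so it determines $\nu$. The second family consists of the integrals $\int e^{-\theta N^g(W)}F(N^g(W))\,\dx\nu$. They determine the finite numbers $\nu(W\leq-g\text{ on }J)$. For fixed $J$ these events form a $\pi$-system that generates the Borel sets of $C(J)$ and exhausts it. So the second family also determines $\nu$.

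Suppose that $\mu$ and $\mu'$ give the same $\nu$. Then they give the same joint law of $(w,M^h)$. Hence $\mu(h\leq w+m)=\mu'(h\leq w+m)$ for almost every $w$ and all rational $m$.

Let $f$ be continuous, with $f-\theta|x|$ bounded. Given $\e>0$, choose $K$ and $c<\theta$ with $\mu(\U_{K,c})\geq1-\e$. For large $n$ and a suitable $m$, the following event has positive probability: $f\leq w+m\leq f+\e$ on $[-n,n]$, and $w+m\geq K+c|x|$ elsewhere. Therefore
\[
\mu(h\leq f)-\e\leq\mu'\big(h\leq f+\e\text{ on }[-n,n]\big).
\]
Let $n\to\infty$ and $\e\to0$, and then exchange $\mu$ and $\mu'$. We find $\mu(h\leq f)=\mu'(h\leq f)$. These events form a generating $\pi$-system on $\U_\theta$.
\end{proof}

\section{About the TASEP and the Airy processes}\label{SectTASEP}

\subsubsection*{(1) Approximate solutions}
\begin{proof}[Proof of Corollary~\ref{CorCrit}]
Given any subsequence, pass to a further one along which $\mu^n_t$ converges for all rational $t$. Since $\Lg V_\kappa$ is bounded, the functions $t\mapsto\int V_\kappa\dx\mu^n_t$ are uniformly Lipschitz, up to errors that vanish for each $t$. So they converge for all $t$. By tightness and Proposition~\ref{PropInjective}, $\mu_t^n$ converges for all $t$. The functions $V_\kappa$ and $\Lg V_\kappa$ are bounded, and continuous on each $\U_{K,c}$. Hence the limit solves (\ref{eqForward}). By the uniqueness proved in Section~\ref{SectDual}, it does not depend on the subsequence.
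\end{proof}

\subsubsection*{(2) The generator of the TASEP}
In this part and the next we also allow negative $\theta$. The lattice is $\frac12\delta^2\Z$, and $\la\kappa,w\ra$ denotes the Riemann sum. We modify $\kappa$ by $\Or(\delta^2)$ so that its Riemann sum equals its integral.

Let $w$ now be the random walk with $w(0)=0$ and steps $\pm\delta$. Moving away from the origin, a step is upwards with probability $e^\gamma/(2\cosh\gamma)$, where $\gamma=\theta\delta/2$. This walk converges to $B+\theta|x|$. Denote by $s_x^-$ and $s_x^+$ the signs of its slope to the left and to the right of the site $x$. For a rescaled height function $h$, put
\[
M=\max(h-w),\qquad G=e^{\zeta M+\la\kappa,w\ra},\qquad V^\delta_\kappa(h)=\E G .
\]
Let $\sigma_x$ be the sign of $\max_{y\leq x}(h-w)-\max_{y>x}(h-w)$. It is nondecreasing in $x$, and it vanishes exactly between the first and the last maximizer.

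\begin{prop}\label{PropTASEP}
Let $c<\theta$, let $\delta$ be small, and suppose that $h_0^\delta-c|x|$ is bounded above. Then
\[
\E V_\kappa^\delta(h_t^\delta)-V^\delta_\kappa(h^\delta_0)=\int_0^t\E\,\Lg^\delta V^\delta_\kappa(h_s^\delta)\,\dx s,
\]
where, uniformly in $h$,
\begin{equation}\label{eqDiscrete}
\Lg^\delta V_\kappa^\delta(h)=\E\Big[G\Big(\frac{\theta^3}{12}+\frac\delta4\sum_x\kappa(x)s_x^-\big(\zeta\sigma_x+2k(x)-\zeta s_x^+\Id_{[\sigma_x=0]}\big)\Big)\Big]+\Or(\delta).
\end{equation}
These functions are uniformly bounded. If $h^\delta\to h$ in $\U_{K,c}$, then $V_\kappa^\delta(h^\delta)\to V_\kappa(h)$ and $\Lg^\delta V_\kappa^\delta(h^\delta)\to\Lg V_\kappa(h)$.
\end{prop}
\begin{proof}
First take the maximum only over a window $[-R,R]$ that contains the support of $\kappa$. Then $V_\kappa^\delta$ is the local function
\[
\sum_Wm(W)\,\Id_{[\max(h-W)=0]}\,e^{\la\kappa,W\ra},\qquad m(W)=\frac{e^{\theta(W(-R)+W(R))/2}}{(2\cosh\gamma)^{4R/\delta^2}} .
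\]
The sum runs over lattice paths $W$ on the window with $h-W\in2\delta\Z$.

A flip of $h$ at an interior site $x$ changes $\max(h-W)$ only if $x$ is the unique maximizer. In that case $h$ has a local maximum at $x$, $W$ has a local minimum there, and $\max(h-W)$ drops by $2\delta$. Exactly the same is true for flipping a local minimum of $W$ upwards. So the flips of $h$ can be transferred to $W$.

Interior flips preserve $m$. Summing by parts over $W$, we obtain downward flips acting on $e^{\la\kappa,W\ra}$, plus the number of local maxima of $W$ minus the number of local minima. That difference is half the first slope sign minus half the last one. Now let $R\to\infty$. These two signs become independent of $G$, and the difference has mean $-\tanh\gamma$. The probability of a maximizer at $\pm R$ tends to $0$. All terms are bounded for fixed $\delta$, and $h_s^\delta\leq h_0^\delta+\delta^{-2}s$. Dynkin's formula therefore passes to the limit. Including the drift $\delta^{-2}t$, we get
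\[
\Lg^\delta V^\delta_\kappa=\E\Big[G\Big(\frac\zeta{\delta^2}-\frac{2\tanh\gamma}{\delta^3}+\frac1{2\delta^3}\sum_x(1+s_x^-)(1-s_x^+)\big(e^{-\delta^3\kappa(x)}-1\big)\Big)\Big].
\]
Expand in $\delta$. The terms of order $\delta^{-2}$ cancel because $\zeta=\theta+\int\kappa$. After a summation by parts, $\sum\kappa(x)(s_x^--s_x^+)$ is $\Or(\delta)$ in $L^2$. Thus
\begin{equation}\label{eqWick}
\Lg^\delta V^\delta_\kappa=\E\Big[G\Big(\frac{\theta^3}{12}+\frac12\sum_x\kappa(x)s_x^-s_x^+\Big)\Big]+\Or(\delta).
\end{equation}

Reverse the step $s_x^+$ by adding $\delta s_x^+$ to $w$ at all sites $\leq x$ and subtracting it at all sites $>x$. Call the result $w^x$. This map preserves $m$, so
\[
\E[Gs_x^-s_x^+]=\tfrac12\E\big[s_x^-s_x^+(G(w)-G(w^x))\big].
\]
The two one-sided maxima differ by a multiple of $2\delta$. Checking the three values of $\sigma_x$ gives
\[
G(w^x)=G(w)e^{-\delta\eta_x},\qquad\eta_x=s_x^+\big(\zeta\sigma_x+2k(x)\big)-\zeta\Id_{[\sigma_x=0]},
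\]
with $k$ understood as a Riemann sum. Expand $1-e^{-\delta\eta_x}$ in (\ref{eqWick}). The linear term gives (\ref{eqDiscrete}). The cubic remainder contributes $\Or(\delta)$, since there are $\Or(\delta^{-2})$ sites. The quadratic term is $\delta^2$ times sums of smooth weights multiplied by $s_x^-$ or by $s_x^-s_x^+$, taken over the three intervals on which $\sigma_x$ is constant. By the maximal inequality these sums are $\Or(\delta^{-1})$ in $L^2$. So this term is also $\Or(\delta)$. The same inequality shows that (\ref{eqDiscrete}) is bounded.

Finally, let $h^\delta\to h$. Couple the walks so that they converge locally uniformly to $B+\theta|x|$ and share a random lower bound of slope larger than $c$. Then $M\to M^h$, and all maximizers converge to $X$. By Donsker's theorem the partial sums of $\delta s_x^-s_x^+$ are tight among continuous functions. So the term containing $\Id_{[\sigma_x=0]}$ vanishes in the limit. The remaining terms converge to (\ref{eqExplicit}).
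\end{proof}

\subsubsection*{(3) Existence and convergence}
\begin{proof}[End of the proof of Theorem~\ref{ThmMain}]
Let $h_0^\delta\to h_0$ in $\U_{K,c}$, with $c<\theta$. We first show that $h_t^\delta$ is tight for each $t$.

Fix $\theta'\in(c,\theta]$ and a smooth probability density $\kappa_0$ with compact support. Apply Proposition~\ref{PropTASEP} with $\theta'$ in place of $\theta$ and with $\kappa=(-\theta'+\I u)\kappa_0$, $|u|\leq1$. Then $\zeta=\I u$. Up to normalization, $\E V^\delta_\kappa(h_t^\delta)$ is the characteristic function of $M+\la\kappa_0,w\ra$ under the law tilted by $e^{-\theta'\la\kappa_0,w\ra}$. We claim that
\begin{equation}\label{eqSmallU}
|\Lg^\delta V_\kappa^\delta|\leq C(|u|+\delta).
\end{equation}
At $u=0$ the function $V_\kappa^\delta$ does not depend on $h$, so (\ref{eqDiscrete}) vanishes. For general $u$, take an interval that contains $0$ and the support of $\kappa_0$ in its interior. Let $M_0$ be the value of $M$ when the increments of $w$ in this interval are set to zero. Then $|M-M_0|$ is at most the maximum of $|w|$ on the interval, and $M_0$ is independent of the increments there. So (\ref{eqDiscrete}) equals $\E e^{\I uM_0}$ times its value at $u=0$, up to $\Or(|u|+\delta)$. This proves (\ref{eqSmallU}).

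At time $0$ the variable $M$ is tight. By (\ref{eqSmallU}) and L\'evy's criterion it is tight at time $t$, for every $\theta'\in(c,\theta]$. Take $\theta'<c'<\theta$. The inequality
\[
\sup(h_t^\delta-c'|x|)\leq M+\sup(w-c'|x|)
\]
gives the upper bound required for tightness. For $\theta'=\theta$, this upper bound and the tightness of $M$ confine the maximizer of $h^\delta_t-w$ to a bounded set. This gives the required lower bound.

By Proposition~\ref{PropTASEP}, the laws of $h_t^\delta$ satisfy the hypotheses of Corollary~\ref{CorCrit}. So they converge to a solution $P_t(h_0,\cdot)$ of the forward equation. Every $h_0\in\U_\theta$ arises in this way: take the maximum of finitely many lattice wedges placed at dense points of its graph. Mixing over $h_0$ gives a solution for every initial law. This completes (a).

The convergence holds for every approximating sequence. It is therefore uniform on each $\U_{K,c}$, and $P_t(h_0,\cdot)$ is continuous there. Together with tightness and the Markov property of the TASEP, this shows that the finite-dimensional distributions converge to those of a Markov process with transition probabilities $P_t$. By the Markov property and the forward equation, this process solves the martingale problem. This completes (b) and (c).
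\end{proof}

\subsubsection*{(4) The Airy$_2$ process}
\begin{proof}[Proof of Corollary~\ref{CorStein}]
Put $h_t(x)=t^{1/3}\mathfrak h(t^{-2/3}x)$ and $\kappa_t(y)=t\kappa(t^{2/3}y)$. By Brownian scaling,
\[
V_\kappa(h_t)=V_{\kappa_t}(\mathfrak h),\qquad\Lg V_\kappa(h_t)=t^{-1}\Lg V_{\kappa_t}(\mathfrak h).
\]
Moreover $t\,\partial_t\kappa_t=\kappa_t+\frac23y\kappa_t'$. So (\ref{eqStein}) holds for all admissible $\kappa$ if and only if the laws of $h_t$ solve the forward equation on $t>0$.

Since $\mathfrak h\in\U_0$ decays at least linearly, $h_t$ converges to the narrow wedge as $t\to0$, within some random $\U_{K,c}$ with $c<0$. If (\ref{eqStein}) holds, Theorem~\ref{ThmMain} shows that $\mathfrak h$ has the law of the narrow wedge solution at time $1$. Conversely, that solution has the above self-similar form. It therefore satisfies (\ref{eqStein}). Its variable $M^{\mathfrak h}$ has the Baik-Rains law~\cite{BR00}, which has finite variance.
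\end{proof}

\appendix

\section{Explicit form of the generator}\label{AppExplicit}
The functional $G=e^{\zeta M^h+\la\kappa,w\ra}$ has degree $-\theta$. The maximum $M^h$ is Lipschitz in $w$, and its derivative in a bounded continuous direction $u$ is $-u(X)$. Hence
\[
D_yG=G\,m(y),\qquad m(y)=\tfrac12\zeta\sgn(y-X)+k(y).
\]
Let $w_\ell(y)$ and $m_\ell(y)$ be the averages of $w$ and $m$ over $[y,y+\ell]$. Then $w_\ell'(y)=(W(y+\ell)-W(y))/\ell$. Apply (\ref{eqIBP}) to $Gw_\ell'(y)$, with $f=\ell^{-1}\Id_{[y,y+\ell]}$. This gives
\begin{equation}
\E\big[G\big(w_\ell'(y)^2-2/\ell\big)\big]=2\,\E\big[G\,m_\ell(y)\,w_\ell'(y)\big].
\end{equation}
Multiply by $\frac14\kappa(y)$ and integrate by parts in $y$. The result is $-\frac12\E[G\int w_\ell\,\dx(\kappa m_\ell)]$. The measures $\dx(\kappa m_\ell)$ have bounded total variation and converge weakly to $\dx(\kappa m)$, while $w_\ell\to w$ locally uniformly. The limit is $\frac12\E[G\int\kappa m\,\dx w]$, which proves (\ref{eqExplicit}).

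\section{Near-ties of the soft maximum}\label{AppTies}
\begin{prop}\label{PropTies}
Let $\Theta$ be as in (\ref{eqTheta}), with $\E\Theta^{10}<\infty$. There is a constant $C$ such that, for every soft maximum $M$ and every $j\in\Z$,
\begin{equation}
\E\Big[\Theta^5\int_j^{j+1}D_y^2M\,\dx y\Big]\leq C(1+|j|).
\end{equation}
\end{prop}
\begin{proof}
Let $\bar x$ be the point of $[j,j+1]$ nearest to $x$. Since $D_y^2M=\alpha\Var_p(\Id_{(y,\infty)})$,
\begin{equation}\label{eqPairs}
\int_j^{j+1}D_y^2M\,\dx y=\frac\alpha2\iint|\bar x-\bar x'|\,p(x)p(x')\,\dx x\,\dx x' .
\end{equation}
For $k\geq0$ and $0\leq i\leq2^k$, define the hat functions $u_{k,i}(x)=(1-|2^k(\bar x-j)-i|)_+$. For each $k$ they sum to one.

Given $\bar x\neq\bar x'$, choose $k$ with $2\cdot2^{-k}\leq|\bar x-\bar x'|<4\cdot2^{-k}$. Some hat of level $k$ is at least $\frac12$ at $x$ and zero at $x'$. Hence
\[
|\bar x-\bar x'|\leq16\sum_{k}2^{-k}\sum_i\big(u_{k,i}(x)-u_{k,i}(x')\big)^2 ,
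\]
and (\ref{eqPairs}) is at most $16\sum_k2^{-k}\sum_i\alpha\Var_p(u_{k,i})$.

Let $u=u_{k,i}$ and let $\nabla_u$ be the derivative in the direction $u$. We have $\nabla_u\la p,u\ra=-\alpha\Var_p(u)$. The functional $\Theta^5\la p,u\ra$ depends only on the increments of $w$, so Gaussian integration by parts gives
\begin{equation}
\E\big[\Theta^5\alpha\Var_p(u)\big]=\E\Big[\la p,u\ra\Big(\nabla_u\Theta^5-\frac12\Theta^5\int u'\,\dx B\Big)\Big].
\end{equation}
Here $|\nabla_u\Theta^5|\leq C2^{k/4}\Theta^5$ and $|\int u'\dx B|\leq2\cdot2^{3k/4}\|B\|_{|j|+1}$. Sum over $i$, using $\sum_i\la p,u_{k,i}\ra=1$. By the Cauchy-Schwarz inequality, level $k$ contributes at most $C2^{-k/4}(1+|j|)$. These bounds are summable in $k$.
\end{proof}

\end{document}
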